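\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\alg}{\mathcal A}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{titlepage}
\title{Posted Prices for Metric Matching and $k$-Server}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We study online metric matching and the $k$-server problem when each
arriving agent picks her own server and the designer can only post prices.
We give a family of mechanisms that turn any online algorithm into posted
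prices. On every request sequence the cost grows by a factor of at most $3$
in tree metrics and at most $2k-1$ in general metrics with $k$ servers.
Consequently, posted prices are $O(\log^2 n)$-competitive for matching on
trees and $O(k^2)$-competitive for $k$-server in every metric. A refinement
shows that the optimal competitive ratio of deterministic posted prices for
matching in general metrics is $\Theta(n)$, where the best bound known to us
was $2^n-1$.
\end{abstract}
\end{titlepage}

\section{Introduction}

An online algorithm for a service problem sees a request and then decides
which server will handle it. The competitive analysis of such algorithms is
well developed, most of all for metric matching and the $k$-server problem.
It assumes that the designer learns the request before acting and can enforce
her decision.

Often she can do neither. A driver looking for parking does not announce a
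destination and wait for an assignment. She looks at the rates and parks
where it suits her. A passenger compares waiting times and surcharges and
books the car she prefers. The designer's only instrument is a price on each
server, which must be set before the next customer is known. Without prices,
customers take the nearest server. This behavior has competitive ratio
$2^n-1$ for matching with $n$ servers \citep{KP93} and unbounded ratio for
$k$-server.

\citet{CEFJ15} asked how much of the power of online algorithms can be
recovered by prices. The answers so far have come one geometry at a time.
For $k$-server, competitive prices are known on trees and for two servers.
For matching, polylogarithmic ratios are known on the line and on spiders.
This work leaves two basic questions open. Are there competitive prices for
$k$-server in general metrics, with any ratio that depends only on $k$? Are
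there polylogarithmically competitive prices for matching on trees
\citep{BGKP20,BGP21}? We answer both questions affirmatively. We also
determine, up to a constant factor, the optimal ratio of deterministic prices
for matching in general metrics.

\paragraph{Problem Statement}
Servers are located in a metric space, and agents arrive one at a time. The
problem of \emph{competitive pricing} is to find a mechanism with the
following properties.
\begin{enumerate}[C1.]
\item Before each arrival it posts a price on every available server. The
prices depend only on earlier requests, earlier choices, and the mechanism's
own coins.
\item The arriving agent takes a server that minimizes distance plus price.
She may break ties arbitrarily.
\item The total distance between agents and their servers is competitive
with the offline optimum, whatever the requests and however ties are broken.
\end{enumerate}
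Prices are transfers and do not count toward the cost. We assume that the
mechanism learns where an agent was once she has been served. For $k$-server
this is automatic, since the server moves there.

\paragraph{Approach and Results.}
We obtain the following guarantees.
\begin{itemize}
\item \emph{Tree metrics.} Every online algorithm can be turned into posted
prices at $3$ times its cost on every sequence. No smaller factor is
possible. This gives $O(\log^2 n)$-competitive randomized prices for matching
on trees.
\item \emph{General metrics.} Every online algorithm with at most $k$
available servers can be turned into posted prices at $2k-1$ times its cost
on every sequence. This gives $(2k-1)^2$-competitive deterministic prices for
$k$-server.
\item \emph{Matching in general metrics.} There are $14n$-competitive
deterministic prices. No deterministic algorithm beats $2n-1$, even one that
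sees the requests and enforces its choices.
\end{itemize}
Both reductions also apply to the $k$-taxi problem. We do not obtain a
polylogarithmic ratio for matching in general metrics, or ratio $O(k)$ for
$k$-server.

Our construction resembles the surrogate-ranking mechanism of \citet{HT19}. That
mechanism separates incentives from allocation. An agent competes for one of
$T$ slots against $T-1$ samples from her own population, so each slot is hers
with probability $1/T$. The allocation algorithm runs only on surrogates
attached to the slots. The agent therefore faces a simple auction however
complicated the algorithm is.

An adversarial request sequence has no population to sample from. Our main
observation is that \emph{an online algorithm supplies one}. Simulate the
algorithm on its own copy of the $k$ servers, which we call surrogates. The
next request is close to some surrogate, in the sense that the algorithm will
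pay the distance between them. We therefore treat the locations of the
surrogates as the agent's population. We imagine an auction of the $k$ real
servers to the agent and to $k-1$ stand-ins, who occupy all surrogate
locations but a random one. On the line this auction is rank-based: the agent
gets the server whose rank among the servers is her rank among the stand-ins.
In any metric its Vickrey prices can be computed before she arrives.

We post the \emph{expectation} of these prices. The agent's choice then
minimizes her average regret over $k$ auctions, and an exchange argument
shows that one server has small regret in all of them. With probability $1/k$
the omitted stand-in is the surrogate that the algorithm is about to use. The
regret in that auction bounds how far the real servers drift from the
surrogates. This is the source of the factor $2k-1$. The other two results
come from better ways of averaging.

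\paragraph{Related Work}
\citet{CEFJ15} introduced the model. They gave $k$-competitive prices for
$k$-server on the line, and prices for matching on the line whose ratio is
logarithmic in the aspect ratio. \citet{CEFJ19} extended the $k$-server
result to trees. The $10$-competitive two-server algorithm of \citet{IR91}
has the form of a pricing rule in every metric. For matching,
\citet{BGKP20} obtained polylogarithmic prices on trees for the special case
of metrical search, \citet{BGP21} did so for matching on spiders, and
\citet{AAP23} achieved $O(\log n)$ on the line. These results exploit the fact
that priceable algorithms on trees can be characterized by monotonicity
conditions, and they construct particular monotone algorithms. We know of no
earlier bound for matching in general metrics better than that of zero
prices. A general reduction should not be taken for granted: for makespan on
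unrelated machines, prices are exponentially worse than online algorithms
\citep{FFR17}.

Competition against replicas was used for black-box reductions in Bayesian
mechanism design by \citet{HKM11}; see also \citet{BH11}. \citet{BHKKO24}
convert prophet inequalities into posted prices. These reductions, like that
of \citet{HT19}, need a prior distribution. Ours does not.

Several of our tools are standard. Tracking a simulated algorithm through a
minimum-cost matching is a common device, used for example by \citet{CEFJ19}
and \citet{ACEPS23}. \citet{CEFF16} derive dynamic prices from shortest paths
in the residual graph of an optimal matching, for buyers whose values are
known exactly. The difficulty here is that the agent is only near a stand-in,
and we must bound the damage by that distance. Averaging the rows of a
shortest-path matrix to find an interior dual solution appears in max algebra
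\citep{SSB09}. Our prices for trees are a midpoint of extreme market-clearing
prices, in the spirit of the fair division point of \citet{T81}.

\paragraph{Organization}
Section~\ref{sec:prelim} gives the model. Section~\ref{sec:spm} defines
surrogate-pricing mechanisms and analyzes an agent's best response.
Section~\ref{sec:error} proves the two reductions. Section~\ref{sec:ratios}
derives competitive ratios, including the tight bound for matching.

\section{Preliminaries}
\label{sec:prelim}

Let $(X,d)$ be a metric space. A \emph{configuration} is a finite multiset of
points, which gives the locations of the available servers. We identify a
multiset with its counting measure and a point with a unit mass, and we add
and subtract them accordingly.

A \emph{service problem} starts from a known configuration $B_1$. The request
in round $t$ consists of a point $r_t$ and a multiset $Q_t$. One server
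$b_t\in B_t$ serves it at cost $d(r_t,b_t)$, and the next configuration is
\[
B_{t+1}=B_t-b_t+Q_t .
\]
We assume that a server is available in every round. In \emph{metric
matching}, $Q_t=\emptyset$ and $n=|B_1|$. In the \emph{$k$-server problem},
$Q_t=\{r_t\}$ and $k=|B_1|$. In the hard \emph{$k$-taxi problem}
\citep{CK19}, $Q_t$ is the passenger's drop-off point.

An \emph{online algorithm} chooses the server after seeing the request. For
$k$-server and $k$-taxi, the triangle inequality shows that moving one server
per round is without loss. A \emph{pricing mechanism} instead posts prices
$p_t$ on $B_t$ before round $t$, and $b_t$ is an arbitrary minimizer of
$d(r_t,b)+p_t(b)$. Adding a constant to all prices in a round does not affect
the choice, so prices can be made nonnegative. Competitive ratios have their
usual meaning. The adversary is oblivious for randomized algorithms, and an
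additive constant is allowed for $k$-server.

\paragraph{Transport Cost}
For configurations $A$ and $B$ of equal size, let $\norm{A-B}$ be the minimum
cost of a perfect matching between them. We use three standard facts. First,
this quantity depends only on the signed measure $A-B$; that is, common
points cancel. Second, $\norm{\xi+\zeta}\le\norm{\xi}+\norm{\zeta}$ for any
two such signed measures. Third, on a tree with edge lengths $\ell_e$,
\begin{equation}
\label{eq:treecost}
\norm{\xi}=\sum\nolimits_e \ell_e\,|\xi(S_e)|,
\end{equation}
where $S_e$ is either side of edge $e$. A \emph{tree metric} is one in which
every finite subset embeds isometrically in an edge-weighted tree.

\section{Surrogate-Pricing Mechanisms}
\label{sec:spm}

Our mechanisms run an online algorithm $\alg$ on a private copy of the
servers. We write $A_t$ for its configuration before round $t$, and
$a_t\in A_t$ for the server it uses in that round. Thus $A_1=B_1$ and
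$A_{t+1}=A_t-a_t+Q_t$. The simulation depends on the requests but not on the
agents' choices. For points $x,y\in X$, define the \emph{residual distance}
\[
h_t(x,y)=\norm{A_t-B_t-x+y}-\norm{A_t-B_t}.
\]

\begin{definition}
\label{def:spm}
A \emph{surrogate-pricing mechanism} (SPM) is specified by an online
algorithm $\alg$ and, for each round $t$, a finitely supported distribution
$\mu_t$ on $X$ that is determined before the round. In round $t$ it acts as
follows.
\begin{enumerate}[1.]
\item Post the price $p_t(b)=\sum_y\mu_t(y)\,h_t(y,b)$ on each $b\in B_t$.
\item Let the agent choose a server.
\item Give the request to $\alg$ and update the surrogates.
\end{enumerate}
The \emph{symmetrized} SPM fixes a point $o\in X$ and instead posts
$p_t(b)=\frac12\bigl(h_t(o,b)-h_t(b,o)\bigr)$.
\end{definition}

To interpret these prices, take $y\in A_t$ and place stand-ins at $A_t-y$. If
the agent takes $b$, the stand-ins share the other real servers at cost
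$\norm{(A_t-y)-(B_t-b)}$. Up to a term that does not depend on $b$, this cost
is both $h_t(y,b)$ and the agent's Vickrey payment. Each price can be computed
from minimum-cost matchings, one for each point in the support of $\mu_t$.

It matters that we post the expected price and not the price of a random
auction. Suppose $A_t=B_t=\{0,1\}$ on the line and the omitted stand-in is
$y=0$. The prices are then $0$ and $1$, and an agent at $1-\eta$ takes the
server at $0$. She travels $1-\eta$ when the algorithm need only pay $\eta$.

\subsection{Residual Distances}

Residual distances can be negative and are not symmetric, but they satisfy
the triangle inequality. We drop the subscript $t$ when the round is fixed.

\begin{lemma}
\label{lem:residual}
Residual distances have the following properties.
\begin{enumerate}[(i)]
\item $|h(x,y)|\le d(x,y)$ for all $x,y\in X$.
\item $h(x,z)\le h(x,y)+h(y,z)$ for all $x,y,z\in X$.
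\item For each $a\in A$ there is a $b^*\in B$ with $h(a,b^*)=-d(a,b^*)$.
\end{enumerate}
\end{lemma}

The proof is an alternating-path argument and appears in
Appendix~\ref{app:residual}. We charge each round for its cost and for the
change in the distance between the real and surrogate configurations. That
is, the \emph{amortized cost} of round $t$ is
\[
E_t=d(r_t,b_t)+h_t(a_t,b_t).
\]

\begin{lemma}
\label{lem:amortize}
On every finite request sequence, $\sum_t d(r_t,b_t)\le\sum_t E_t$.
\end{lemma}
\begin{proof}
The multiset $Q_t$ is added to both configurations, so
$A_{t+1}-B_{t+1}=A_t-B_t-a_t+b_t$. Hence
$h_t(a_t,b_t)=\norm{A_{t+1}-B_{t+1}}-\norm{A_t-B_t}$. These terms telescope to
a nonnegative number because $A_1=B_1$.
\end{proof}

\subsection{Best Responses in Surrogate-Pricing Mechanisms}

The next lemma is the core of the analysis. It says that a round is cheap
whenever $\mu$ puts enough weight near the surrogate that the algorithm uses.

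\begin{lemma}
\label{lem:response}
Consider a round of an SPM with request at $r$, in which $\alg$ uses $a$ at
cost $\delta=d(r,a)$. Let $Y$ be a set of points within distance $\rho$ of
$a$, with $\mu(Y)>0$. For every best response $\hat b$ of the agent,
\[
d(r,\hat b)+h(a,\hat b)\;\le\;\Bigl(\frac{2}{\mu(Y)}-1\Bigr)\delta+2\rho .
\]
\end{lemma}

\begin{proof}
Write $E$ for the left-hand side. Define the \emph{regret} of server $b$ in
auction $y$ as
\[
R_y(b)=d(r,b)+h(y,b)-h(y,r).
\]
The last term does not depend on $b$. Therefore $\hat b$ minimizes
$\sum_y\mu(y)R_y(b)$ over $b\in B$. By parts (i) and (ii) of
Lemma~\ref{lem:residual}, $h(y,r)\le h(y,b)+d(b,r)$, so every regret is
nonnegative.

Let $b^*$ be the server that Lemma~\ref{lem:residual}(iii) gives for $a$. For
every $y$,
\begin{align}
R_y(b^*)&\le \delta+d(a,b^*)+h(y,a)+h(a,b^*)-h(y,r)\notag\\
&=\delta+h(y,a)-h(y,r).\label{eq:star}
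\end{align}
Since $h(y,a)-h(y,r)\le h(r,a)\le\delta$, we get $R_y(b^*)\le2\delta$. As
regrets are nonnegative, it follows that
\begin{equation}
\label{eq:outside}
R_y(\hat b)-R_y(b^*)\ge-2\delta\qquad\text{for every }y.
\end{equation}

For points near $a$ we have a second bound. From
$h(a,\hat b)\le h(a,y)+h(y,\hat b)$ we obtain
$R_y(\hat b)\ge E-h(a,y)-h(y,r)$. Subtracting \eqref{eq:star} gives
\begin{equation}
\label{eq:inside}
R_y(\hat b)-R_y(b^*)\ge E-\delta-h(a,y)-h(y,a)\ge E-\delta-2\rho
\qquad\text{for }y\in Y.
\end{equation}
Now average over $\mu$, using \eqref{eq:inside} on $Y$ and \eqref{eq:outside}
elsewhere. By the optimality of $\hat b$,
\[
0\ge\mu(Y)\,(E-\delta-2\rho)-\bigl(1-\mu(Y)\bigr)\,2\delta .
\]
Solving for $E$ proves the lemma.
\end{proof}

\section{Simulation Error of Surrogate-Pricing Mechanisms}
\label{sec:error}

We now compare the cost of the mechanism with the cost of the algorithm that
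it simulates.

\begin{theorem}
\label{thm:reduction}
Let $\alg$ be an online algorithm for a service problem. The following bounds
hold for every request sequence, every outcome of the coins of $\alg$, and
every way of breaking ties.
\begin{enumerate}[(a)]
\item In any metric, suppose the servers of $\alg$ always occupy at most $k$
distinct points. Then some SPM costs at most $2k-1$ times as much as $\alg$.
\item In a tree metric, the symmetrized SPM costs at most $3$ times as much
as $\alg$.
\end{enumerate}
Both mechanisms are deterministic if $\alg$ is.
\end{theorem}

Because the bounds hold sequence by sequence, they apply equally to
adversarial, random-order and stochastic arrivals. We prove part (a) in
Section~\ref{sec:general} and part (b) in Section~\ref{sec:trees}.

\subsection{General Metrics}
\label{sec:general}

Here we cannot tell which surrogate will be used, so we give each the same
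weight.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}(a)]
Let $\mu_t$ be uniform on the distinct points of $A_t$. Apply
Lemma~\ref{lem:response} with $Y=\{a_t\}$ and $\rho=0$. Since
$\mu_t(Y)\ge1/k$, we have $E_t\le(2k-1)\,d(r_t,a_t)$. Summing over rounds and
applying Lemma~\ref{lem:amortize} gives the bound.
\end{proof}

\subsection{Tree Metrics}
\label{sec:trees}

On a tree, the residual distance is the sum of a potential difference and a
symmetric term. The symmetrized prices recover the potential, and the agent's
own objective controls the symmetric term.

\begin{lemma}
\label{lem:tree}
Consider a round of the symmetrized SPM in a tree metric with request at $r$,
in which $\alg$ uses $a$. For every best response $\hat b$ of the agent,
$d(r,\hat b)+h(a,\hat b)\le3\,d(r,a)$.
\end{lemma}

\begin{proof}
Embed $A$, $B$, $r$ and $o$ as vertices of an edge-weighted tree. For an edge
directed from $u$ to $v$, let $\phi(u,v)$ be the mass of $A-B$ on the side of
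$u$. This is an integer, and $\phi(v,u)=-\phi(u,v)$. Define $g$ on the
vertices by $g(o)=0$ and
\[
g(v)-g(u)=-\ell_{uv}\sgn\phi(u,v).
\]
Let $z(x,y)$ be the total length of the edges with $\phi=0$ on the path from
$x$ to $y$. The function $z$ is symmetric and satisfies the triangle
inequality.

Adding $y-x$ to $A-B$ lowers $\phi$ by one on each edge of the path directed
from $x$ to $y$, and leaves the other edges unchanged. For an integer $\phi$,
the difference $|\phi-1|-|\phi|$ equals $-\sgn\phi$ if $\phi\neq0$, and equals
$1$ if $\phi=0$. Hence \eqref{eq:treecost} gives
\begin{equation}
\label{eq:split}
h(x,y)=g(y)-g(x)+z(x,y).
\end{equation}
In particular, the posted price of $b$ is $g(b)$.

Let $c(x,y)=d(x,y)+g(y)-g(x)$. This function satisfies the triangle
inequality, and $\hat b$ minimizes $c(r,b)$ over $b\in B$. Per unit of
length, an edge of the path from $x$ to $y$ contributes $(0,0)$, $(1,1)$ or
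$(0,2)$ to the pair $(z,c)$, according as $\phi$ is positive, zero or
negative. Therefore
\begin{equation}
\label{eq:zc}
z(x,y)\le c(x,y)\qquad\text{and}\qquad z(x,y)+c(x,y)\le2\,d(x,y).
\end{equation}

Let $b^*$ be the server that Lemma~\ref{lem:residual}(iii) gives for $a$. By
\eqref{eq:split}, $c(a,b^*)\le d(a,b^*)+h(a,b^*)=0$. It follows that
$c(r,\hat b)\le c(r,b^*)\le c(r,a)$. We conclude that
\begin{align*}
d(r,\hat b)+h(a,\hat b)
&=c(r,\hat b)+g(r)-g(a)+z(a,\hat b)\\
&\le d(r,a)+z(r,a)+z(r,\hat b)\\
&\le d(r,a)+z(r,a)+c(r,a)\\
&\le3\,d(r,a).
\end{align*}
The first line is \eqref{eq:split}. The second uses $c(r,\hat b)\le c(r,a)$
and the triangle inequality for $z$. The third uses
$z(r,\hat b)\le c(r,\hat b)\le c(r,a)$, and the last uses \eqref{eq:zc}.
\end{proof}

Lemmas~\ref{lem:amortize} and~\ref{lem:tree} together prove
Theorem~\ref{thm:reduction}(b). The factor $3$ cannot be improved even for
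two servers on the line; see Appendix~\ref{app:tight}.

\section{Competitive Ratios of Posted Prices}
\label{sec:ratios}

We turn from simulation to competitive analysis. For deterministic matching,
a direct use of Theorem~\ref{thm:reduction}(a) gives $O(n^2)$, since the
algorithm and the reduction each lose a factor of order $n$.
Section~\ref{sec:matching} shows that a better choice of $\mu_t$ makes these
losses add instead of multiply. Section~\ref{sec:instances} applies the
reductions to known algorithms.

\subsection{Optimal Deterministic Prices for Matching}
\label{sec:matching}

Let $\opt_t$ be the minimum cost of matching the first $t$ requests to
distinct servers, with $\opt_0=0$. Let $\Delta_t=\opt_t-\opt_{t-1}$, which is
nonnegative. We need two classical facts.

\begin{theorem}[\citealp{KP93,KMV94}]
\label{thm:permutation}
\leavevmode
\begin{enumerate}[(a)]
\item One can maintain online a matching $M_t$ of the first $t$ requests, of
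cost $\opt_t$, such that the symmetric difference of $M_{t-1}$ and $M_t$ is a
single alternating path $P_t$. This path runs from $r_t$ to a server $a_t$
that $M_{t-1}$ leaves unmatched.
\item For each $n$, there is a metric with $n$ servers in which no
deterministic online algorithm has competitive ratio below $2n-1$.
\end{enumerate}
\end{theorem}

The \emph{permutation algorithm} serves $r_t$ with the server $a_t$ from
part (a). Its available servers $A_t$ are those left unmatched by $M_{t-1}$.
This algorithm can pay much more than $\Delta_t$ in a round, but only when
$P_t$ contains edges of $M_{t-1}$ of large total length. Those edges are known
before the round, so we put weight on them.

\begin{theorem}
\label{thm:matching}
In every metric, some deterministic SPM is $(14n-9)$-competitive for matching
with $n$ servers. Hence the optimal competitive ratio of deterministic posted
prices for metric matching is $\Theta(n)$.
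\end{theorem}

\begin{proof}
Simulate the permutation algorithm. If $\opt_{t-1}=0$, let $\mu_t$ be the
location of a uniformly random server in $A_t$. Otherwise let $\mu_t$ be the
equal mixture of that distribution and the location of a random earlier
request, chosen with probability proportional to the length of its edge in
$M_{t-1}$. In both cases $\mu_t$ is determined before round $t$. The prices
are exact expectations, so the mechanism is deterministic.

Fix a round $t$. Let $m\le\opt_{t-1}$ be the total length of the edges of
$M_{t-1}$ on $P_t$. The other edges of $P_t$ belong to $M_t$ and have total
length $m+\Delta_t$. The path therefore has length $L=2m+\Delta_t$. Let $Y$
be the set of locations of its vertices. Every point of $Y$, including $r_t$,
is within distance $L$ of $a_t$. Lemma~\ref{lem:response} with $\rho=L$ and
$\delta\le L$ gives
\[
E_t\le\Bigl(\frac{2}{\mu_t(Y)}+1\Bigr)L
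=\frac{2\Delta_t}{\mu_t(Y)}+\frac{4m}{\mu_t(Y)}+2m+\Delta_t .
\]

We bound the two fractions using the two halves of the mixture. Since
$a_t\in Y$, we have $\mu_t(Y)\ge1/(2n)$, so the first fraction is at most
$4n\Delta_t$. If $m=0$, the second fraction vanishes. If $m>0$, then $Y$
contains earlier requests whose edges in $M_{t-1}$ have total length at least
$m$. Thus $\mu_t(Y)\ge m/(2\opt_{t-1})$, and the second fraction is at most
$8\opt_{t-1}$. Altogether,
\[
E_t\le(4n+1)\,\Delta_t+10\,\opt_{t-1}.
\]

Let $\opt$ be the final optimum. There are at most $n$ rounds, so
$\sum_t\Delta_t=\opt$ and $\sum_t\opt_{t-1}\le(n-1)\opt$. By
Lemma~\ref{lem:amortize}, the mechanism costs at most $(14n-9)\opt$.

For the lower bound, a deterministic pricing mechanism together with a fixed
tie-breaking rule is a deterministic online algorithm. Hence
Theorem~\ref{thm:permutation}(b) applies to it.
\end{proof}

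\subsection{Prices from Online Algorithms}
\label{sec:instances}

The remaining guarantees follow by substituting known algorithms into
Theorem~\ref{thm:reduction}. We use the following results.

\begin{theorem}
\label{thm:known}
There are online algorithms with the following competitive ratios.
\begin{enumerate}[(a)]
\item For matching in any metric, $O(\log^2 n)$ with randomization
\citep{BBGN14}, and $O(\log n)$ when requests arrive in random order
\citep{R16}.
\item For matching on the line, $O(\log n)$ deterministically \citep{R18}.
\item For $k$-server in any metric, $2k-1$ deterministically \citep{KP95}.
\item For $k$-server in any $N$-point metric, $O(\log^2k\,\log N)$ with
randomization \citep{BCLLM18,FRT04}.
\end{enumerate}
\end{theorem}

Parts (a) and (b) combine with Theorem~\ref{thm:reduction}(b) to resolve the
question for matching on trees.

\begin{corollary}
In every tree metric there are randomized posted prices that are
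$O(\log^2n)$-competitive for matching, and posted prices that are
$O(\log n)$-competitive under random-order arrivals. On the line there are
deterministic $O(\log n)$-competitive posted prices.
\end{corollary}

Parts (c) and (d) combine with Theorem~\ref{thm:reduction}(a) and (b),
respectively, to give prices for $k$-server.

\begin{corollary}
In every metric there are deterministic $(2k-1)^2$-competitive posted prices
for the $k$-server problem. In every $N$-point tree metric there are
randomized $O(\log^2k\,\log N)$-competitive posted prices.
\end{corollary}

Better algorithms give better prices with no further work. A recent preprint
\citep{OAI26} states an $O(\log^2k)$-competitive randomized $k$-server
algorithm for every metric. Given that result, our prices are
$O(k\log^2k)$-competitive in general metrics and $O(\log^2k)$-competitive on
trees. Likewise, the algorithm of \citet{H26} for i.i.d.\ requests from an
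unknown distribution yields $O(1)$-competitive prices for matching on trees in
that model.

Two gaps remain, both in general metrics. For matching, we do not know
whether randomized prices can achieve a polylogarithmic ratio, or any ratio
that is $o(n)$. For $k$-server, the optimal ratio of deterministic prices lies
between the lower bound of $k$ for online algorithms \citep{MMS90} and our
$(2k-1)^2$.

\appendix

\section{Proof of Lemma~\ref{lem:residual}}
\label{app:residual}

Write $\xi=A-B$, so that $h(x,y)=\norm{\xi-x+y}-\norm{\xi}$.

\begin{proof}[Proof of (i)]
This is the triangle inequality for the transport cost, since
$\norm{y-x}=d(x,y)$.
\end{proof}

\begin{proof}[Proof of (ii)]
We must show that
\begin{equation}
\label{eq:exchange}
\norm{\xi-x+z}+\norm{\xi}\le\norm{\xi-x+y}+\norm{\xi-y+z}.
\end{equation}
Form a bipartite graph. Its left vertices are the elements of $A$ and two new
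vertices $y_L,z_L$, located at $y$ and $z$. Its right vertices are the
elements of $B$ and two new vertices $x_R,y_R$, located at $x$ and $y$. Let
$M$ be a minimum-cost perfect matching between $A+y_L$ and $B+x_R$. Let $M'$
be one between $A+z_L$ and $B+y_R$. Their costs are the two terms on the right
of \eqref{eq:exchange}.

Start at $y_L$ and walk along edges of $M$ from left to right and edges of
$M'$ from right to left. The walk is a simple path, because $y_L$ has no edge
in $M'$ and every vertex has at most one edge in each matching. It ends at
$x_R$, the only right vertex covered by $M$ but not $M'$, or at $z_L$, the
only left vertex covered by $M'$ but not $M$. Exchange the edges of $M$ and
$M'$ along this path. The result is two matchings with the same total cost.
\begin{itemize}
\item If the path ends at $x_R$, one matches $A$ to $B$, and the other matches
$A+y_L+z_L$ to $B+x_R+y_R$.
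\item If the path ends at $z_L$, one matches $A+z_L$ to $B+x_R$, and the other
matches $A+y_L$ to $B+y_R$.
\end{itemize}
Common points cancel in the transport cost. So in either case one matching
costs at least $\norm{\xi}$ and the other at least $\norm{\xi-x+z}$. This
proves \eqref{eq:exchange}.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $b^*$ be the partner of $a$ in a minimum-cost perfect matching between $A$
and $B$. Deleting their edge leaves a perfect matching between $A-a$ and
$B-b^*$. Hence $h(a,b^*)\le-d(a,b^*)$, and part (i) gives equality.
\end{proof}

\section{Optimality of the Reduction on Trees}
\label{app:tight}

\begin{proposition}
There is a deterministic online algorithm for matching with two servers on
the line with the following property. For no $\gamma<3$ does a pricing
mechanism always cost at most $\gamma$ times as much as the algorithm.
\end{proposition}

\begin{proof}
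Put the servers at $0$ and $1$. The algorithm serves the first request with
the farther server, and the second request with the remaining one. Consider
the prices that a mechanism posts in the first round. By symmetry, we may
assume that $p(0)\le p(1)$ with positive probability. Let the requests be at
$\frac12-\eta$ and then at $0$, for a small $\eta>0$. The algorithm pays
$\frac12+\eta$ in total. When $p(0)\le p(1)$, the first agent strictly prefers
the server at $0$, and the second agent must take the server at $1$. The
mechanism then pays $\frac32-\eta$. The ratio tends to $3$ as $\eta\to0$.
\end{proof}

\end{document}
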